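\documentclass[11pt]{article}
\usepackage[margin=2.5cm]{geometry}
\usepackage{amsthm,amsmath,amssymb}

\newtheorem{theorem}{Theorem}
\newtheorem{proposition}{Proposition}
\newtheorem{lemma}{Lemma}

\newcommand{\CSP}{\textnormal{CSP}}
\newcommand{\FPT}{\textnormal{\textsf{FPT}}}
\newcommand{\Wone}{\textnormal{\textsf{W}[1]}}
\newcommand{\SSS}{\mathcal{S}}
\newcommand{\FFF}{\mathcal{F}}
\newcommand{\CCC}{\mathcal{C}}
\newcommand{\KKK}{\mathcal{K}}
\DeclareMathOperator{\subw}{subw}
\DeclareMathOperator{\entw}{entw}
\DeclareMathOperator{\lew}{lew}
\DeclareMathOperator{\cl}{cl}
\DeclareMathOperator{\rk}{rk}
\let\epsilon=\varepsilon

\title{Local Entropic Width:\\ Constraint Satisfaction Beyond Submodular Width}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Submodular width marks the boundary of fixed-parameter tractability for the Constraint Satisfaction Problem (CSP) on classes of hypergraphs. Its degree-aware version also accounts for domain sizes, relation sizes and functional dependencies, and it gives the best known general exponent for join-based algorithms. We show that this exponent is not optimal, and that in the presence of functional dependencies it does not even mark the boundary of tractability. We introduce local entropic width, which never exceeds submodular width, and solve CSP with an exponent arbitrarily close to it. The new exponent is strictly smaller already on a hypergraph with 17 vertices and no dependencies. With ternary constraints and functional dependencies, it can be constant while submodular width is unbounded. More generally, we associate with every loopless matroid a class of unbounded submodular width on which CSP is \Wone-hard if the matroid is a limit of entropy functions, and fixed-parameter tractable otherwise. It follows that the boundary of tractability depends on all information inequalities, not only on Shannon's.
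\end{abstract}

\section{Introduction}

Decomposition methods solve the Constraint Satisfaction Problem (CSP) in a running time whose exponent is a width of the constraint hypergraph~\cite{Freuder,GLS}. The hypergraph, however, does not show which variables and constraints are expensive. Ganian, Schidler, Sorge and Szeider~\cite{GSSS} therefore marked domains and relations as light or heavy, and obtained fixed-parameter algorithms whose exponent depends only on the number of heavy objects per bag. They called restrictions of this kind \emph{semi-structural}.

A general language for such restrictions is that of \emph{degree bounds}~\cite{ANS}. A degree bound limits the number of ways in which values for some variables of a constraint extend to others. Light domains and light relations are special cases. So are functional dependencies, which arise whenever a constraint has a key or states an equation $z=x\circ y$. This paper asks which semi-structural restrictions make CSP fixed-parameter tractable, and with what exponent.

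\paragraph{Submodular width}
For hypergraphs without further information, Marx~\cite{Marx} showed that bounded submodular width characterizes fixed-parameter tractability. His lower bound assumed the Exponential Time Hypothesis; Lanzinger~\cite{Lanzinger} recently derived it from $\FPT\neq\Wone$. Abo Khamis, Ngo and Suciu~\cite{ANS} extended submodular width to degree bounds and solved CSP in time roughly $N^{\subw}$, where $N$ is the size of a largest relation. Their analysis uses exactly the Shannon inequalities for entropy. Allowing all information inequalities leads to \emph{entropic width}, and attaining that width by an algorithm is an open problem~\cite{ANS,Tutorial,Jaguar}.

We define \emph{local entropic width}, which lies between the two, and solve CSP in time $N^{\lew+\epsilon}$ (Theorem~\ref{thm:alg}). Every information inequality in $s$ variables can be used to bound the new width, at the cost of a factor of at most $s$ (Proposition~\ref{prop:s}). We give an ordinary hypergraph of submodular width $13/3$ on which the algorithm takes time $O(N^{4.31})$ (Theorem~\ref{thm:plain}). To our knowledge, this is the first proof that an algorithm which only joins, projects and partitions tables can beat submodular width in the worst case.

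\paragraph{Functional dependencies}
One would expect degree-aware submodular width to play the role under degree bounds that submodular width plays in Marx's theorem. Our main result refutes this. There is a class of ternary hypergraphs with functional dependencies whose degree-aware submodular width is unbounded, and for which all solutions can be listed in fixed-parameter time (Theorem~\ref{thm:fpt}). This statement is unconditional. Each dependency has at most two variables on its left side, and one variable would not suffice unless $\FPT=\Wone$ (Proposition~\ref{prop:unary}).

The example is one case of a dichotomy. Each loopless matroid $M$ gives a class $\SSS_M$ of unbounded submodular width. CSP on $\SSS_M$ is \Wone-hard if the rank function of $M$ is a limit of entropy functions, and fixed-parameter tractable otherwise (Theorem~\ref{thm:dich}). Hence, among the widths defined by families of polymatroids with the usual closure properties, only entropic width can characterize tractability (Theorem~\ref{thm:unique}). We prove the hardness half of such a characterization for all classes with complete primal graphs (Theorem~\ref{thm:hard}). We do not obtain a classification of all classes.

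\paragraph{Related work}
Gottlob, Lee, Valiant and Valiant~\cite{GLVV} and Gogacz and Toru\'nczyk~\cite{GT} used entropy to bound the number of solutions under functional dependencies. Abo Khamis, Ngo and Suciu~\cite{ANS} showed that the Zhang--Yeung inequality~\cite{ZY98} improves the exponent of such a bound by a constant factor. Lanzinger, Merkl and Suciu~\cite{LMS} study separations between entropic, submodular and related widths of graphs. Fan, Koutris and Zhao~\cite{FKZ} showed that entropic width governs the size of circuits that represent all solutions. A smaller width or circuit does not by itself give a faster algorithm. Fast matrix multiplication can beat submodular width~\cite{AHS}; we do not use it.

Our algorithm is a version of Marx's uniformization procedure~\cite{Marx}. Abo Khamis and Chen~\cite{Jaguar,Guanaco} have given algorithms of this kind with exponent $\subw+\epsilon$. Our contribution in that part is the analysis. The V\'amos matroid was used to separate Shannon bounds from true ones in network coding~\cite{DFZ}, and Blasiak, Kleinberg and Lubetzky~\cite{BKL} amplified gaps that come from matroids by lexicographic products. We need a different amplification, because the smaller quantity has to remain bounded.

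\paragraph{Outline}
Section~\ref{sec:prelim} fixes notation. Section~\ref{sec:lew} introduces local entropic width and the algorithm, and Section~\ref{sec:plain} applies it to an ordinary hypergraph. Section~\ref{sec:fd} constructs the classes $\SSS_M$. Section~\ref{sec:hard} proves the hardness results and the dichotomy. Section~\ref{sec:concl} states what remains open.

\section{Preliminaries}\label{sec:prelim}

We write $[i]=\{1,\dots,i\}$. Running times refer to a word RAM in which a domain value or a weight occupies one word.

\paragraph{Parameterized complexity}
A problem is \emph{fixed-parameter tractable} if inputs of size $n$ with parameter $k$ can be solved in time $f(k)\cdot n^{O(1)}$ for a computable $f$. Our hardness proof starts from the \Wone-complete \textsc{Clique} problem; see~\cite{Cygan}.

\paragraph{Tree decompositions}
In a hypergraph $(V,E)$ we assume that every vertex lies in a hyperedge. Two vertices are adjacent in the \emph{primal graph} if they share a hyperedge. A \emph{tree decomposition} is a tree whose nodes carry subsets of $V$, called \emph{bags}, such that each hyperedge lies in a bag and the bags containing any given vertex form a subtree. Every clique of the primal graph lies in a bag.

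\paragraph{Constraint satisfaction with degree bounds}
A \emph{table} on a set $A$ of variables is a finite set $T$ of assignments of $A$. Its projection to $Y\subseteq A$ is $T[Y]$. For $X\subseteq Y$, let $\deg_T(Y\mid X)$ be the largest number of tuples in $T[Y]$ that agree on $X$.

A \emph{scheme} $S=(V,E,\Delta)$ consists of a hypergraph and a finite set $\Delta$ of \emph{degree bounds} $(X,Y,b)$. Here $X\subseteq Y\subseteq e$ for some $e\in E$, and $b\in[0,1]$ is rational. An \emph{instance} has a table $R_e$ on each $e\in E$. A \emph{solution} is an assignment of $V$ whose restriction to each $e$ lies in $R_e$. Let $N=\max\{2,\max_e|R_e|\}$. The instance \emph{conforms to $S$ with threshold $d\in\mathbb N$} if for each $(X,Y,b)\in\Delta$ some $e\supseteq Y$ satisfies
\[
\deg_{R_e}(Y\mid X)\le d\cdot N^b .
\]
Unless stated otherwise, $d=1$. The \emph{(functional) dependency} $X\to Y$ is the bound $(X,X\cup Y,0)$. A scheme is \emph{functional} if all its bounds are dependencies. For a class $\SSS$ of schemes, $\CSP(\SSS)$ asks whether a given instance conforming to a given $S\in\SSS$ has a solution. The parameter is the size of $S$.

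\paragraph{Polymatroids and entropy}
A \emph{polymatroid} on $V$ is a monotone submodular function $h\colon 2^V\to\mathbb R$ with $h(\emptyset)=0$. We write $h(A\mid B)=h(A\cup B)-h(B)$, and say that $h$ \emph{obeys} $X\to Y$ if $h(Y\mid X)=0$. A \emph{matroid} is identified with its rank function, an integer polymatroid with value at most~$1$ on singletons. Our matroids are nonempty and loopless, so this value is exactly~$1$.

Random variables $(X_v)_{v\in V}$ with finite ranges define the \emph{entropic} polymatroid $A\mapsto H(X_A)$. Limits of entropic polymatroids are \emph{almost entropic}. They form a closed convex cone~\cite{ZY97}, and the linear inequalities valid on this cone are the \emph{information inequalities}. Almost entropic polymatroids are closed under \emph{substitution}, which turns $h$ and sets $A_1,\dots,A_s\subseteq V$ into the polymatroid $I\mapsto h(\bigcup_{i\in I}A_i)$ on $[s]$. They are also closed under \emph{conditioning} $h\mapsto h(\,\cdot\mid B)$, since conditional entropy is an average of entropies. For $Z\subseteq V$, let $\chi_Z(A)$ be $0$ if $A\subseteq Z$ and $1$ otherwise. This function is entropic: the variables outside $Z$ share one fair bit.

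We need one more closure property, due to Mat\'u\v s and Csirmaz~\cite{MC}, and include its short proof.

\begin{lemma}\label{lem:trunc}
Let $h$ be a polymatroid on $V$, let $L\subseteq V$, and let $0\le t\le h(L)$. The \emph{principal truncation} $h_{L,t}(A)=\min\{h(A),\,h(A\cup L)-t\}$ is a polymatroid. It is almost entropic if $h$ is.
\end{lemma}

\begin{proof}
Both terms of the minimum are monotone and submodular, and their difference $t-h(L\mid A)$ is monotone. The minimum of two such functions is monotone and submodular, and here it vanishes on $\emptyset$.

For the second claim, by continuity we may assume that $h$ is entropic. Let $X$ consist of $q$ independent copies of the underlying variables. Put $Z=\pi(X_L)$, where $\pi$ is a uniformly random function with $2^{\lceil tq\rceil}$ possible values. For every $\pi$ and $A$ we have $H(Z\mid X_A)\le q\min\{t,h(L\mid A)\}+1$. By Jensen's inequality and the law of large numbers,
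\[
\mathbb E_\pi H(Z\mid X_A)\ \ge\ \mathbb E_x\bigl[-\log_2\bigl(\Pr[x_L\mid x_A]+2^{-tq}\bigr)\bigr]\ =\ q\min\{t,h(L\mid A)\}-o(q).
\]
Summing over $A$ shows that one $\pi$ meets all the upper bounds up to $o(q)$. For this $\pi$ we get $H(X_A\mid Z)=H(X_A)+H(Z\mid X_A)-H(Z)=q\,h_{L,t}(A)+o(q)$.
\end{proof}

Conditioning is the case $t=h(L)$, and the ordinary truncation $\min\{h,\tau\}$ is the case $L=V$.

\paragraph{Submodular and entropic width}
A polymatroid $h$ \emph{fits} a scheme $S$ if $h(e)\le1$ for all $e\in E$ and $h(Y\mid X)\le b$ for all $(X,Y,b)\in\Delta$. The \emph{width} of $h$ is the minimum, over all tree decompositions, of the largest value of $h$ on a bag. The (degree-aware) \emph{submodular width} $\subw(S)$ is the supremum of the widths of all fitting polymatroids. The \emph{entropic width} $\entw(S)$ is the same supremum over almost entropic ones~\cite{ANS}. If the primal graph is complete, the width of $h$ is $h(V)$.

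A light variable $v$ in the sense of~\cite{GSSS} is the bound $(\emptyset,\{v\},0)$ with threshold $d$, and a light hyperedge $e$ is the bound $(\emptyset,e,0)$. A load-$c$ tree or hypertree decomposition then shows that $\subw(S)\le c$.

\section{Local Entropic Width}\label{sec:lew}

An algorithm with a budget of $N^c$ steps can store tables only for some sets of variables. On each such set, however, its table is a probability space, and so all information inequalities hold there. This motivates the following definition.

A polymatroid $h$ is \emph{$c$-entropic} if its restriction to $U$ is almost entropic for every $U\subseteq V$ with $h(U)<c$. The \emph{local entropic width} $\lew(S)$ is the supremum of all $c$ such that some $c$-entropic polymatroid fits $S$ and has width at least $c$. The definitions give
\[
\entw(S)\le\lew(S)\le\subw(S)\le|V|.
\]

\begin{theorem}\label{thm:alg}
Given a scheme $S=(V,E,\Delta)$, a rational $\epsilon\in(0,1]$, and an instance conforming to $S$ with threshold $d$, one can decide the instance in time
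\[
f(S,\epsilon)\cdot d^{|\Delta|}\cdot N^{\max\{1,\lew(S)\}+\epsilon},
\]
where $f$ is computable. If tuples have weights, a solution of minimum total weight is found in the same time. All solutions can be listed with additional time $f(S,\epsilon)\cdot d^{|\Delta|}\log N$ per solution.
\end{theorem}

We first reduce to $d=1$. For a bound $(X,Y,b)$, take the table that witnesses it, and divide the $Y$-extensions of each $X$-value into at most $2d$ numbered groups of size at most $N^b$. Branch on the number of the group. Doing this for all bounds gives at most $(2d)^{|\Delta|}$ instances. We keep the original value of $N$ for all of them.

Let $n=|V|$, and fix rationals $c\ge1$ and $\eta\in(0,1]$. A \emph{state} consists of a family $\FFF\subseteq2^V$ closed under subsets and a table $T_A$ on each $A\in\FFF$. Initially, $\FFF$ consists of the subsets of hyperedges, and $T_A=\bigcap_{e\supseteq A}R_e[A]$. We abbreviate $\deg_{T_A}(A\mid B)$ to $\deg(A\mid B)$. Following Marx~\cite{Marx}, we process a state as follows.
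\begin{enumerate}
\item \emph{Clean.} For all $B\subseteq A\in\FFF$, delete the tuples of $T_A$ whose restriction is not in $T_B$, and the tuples of $T_B$ with no extension in $T_A$. Repeat until $T_A[B]=T_B$ always holds. Discard the state if the tables are empty.
\item \emph{Split.} Suppose $\deg(A\mid B)>N^\eta|T_A|/|T_B|$ for some $B\subseteq A\in\FFF$. Call a tuple of $T_B$ heavy if it has more than $N^{\eta/2}|T_A|/|T_B|$ extensions in $T_A$. Recurse on two states: one keeps only the heavy tuples of $T_B$, and the other keeps only the rest.
\item \emph{Join.} Otherwise, suppose $A,B\in\FFF$ satisfy $A\cup B\notin\FFF$ and $|T_A||T_B|/|T_{A\cap B}|\le N^c$. Let $T_{A\cup B}$ be the join of $T_A$ and $T_B$. Add $A\cup B$ and its missing subsets to $\FFF$, with the projections of the join as tables, and recurse.
\item \emph{Finish.} Otherwise, look for a tree decomposition with all bags in $\FFF$, and output it with the tables of its bags. If there is none, the procedure \emph{fails}.
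\end{enumerate}

\begin{lemma}\label{lem:time}
The recursion has depth at most $1+2\cdot3^n(c+2)/\eta$, and all tables have size at most $N^{c+\eta}$. If the procedure does not fail, the set of solutions is the union, over all outputs, of the join of the bag tables.
\end{lemma}

\begin{proof}
A join is computed only when no split applies. Its size is then at most $|T_A|\deg(B\mid A\cap B)\le N^{c+\eta}$.

In a cleaned, nonempty state, give each pair $B\subseteq A\subseteq V$ the value $\log_N\deg(A\mid B)$ if $A\in\FFF$, and $c+2$ otherwise. The $3^n$ values are nonnegative and never increase. A join lowers one of them by at least~$1$. In the heavy branch of a split, $|T_B|=\deg(B\mid\emptyset)$ falls by a factor of at least $N^{\eta/2}$. In the other branch, $\deg(A\mid B)$ does. This bounds the depth.

A solution whose restrictions lie in all tables keeps this property under cleaning, under joins, and in one branch of each split. So it lies in the join of some output. Conversely, each hyperedge $e$ lies in a bag $A$, and $T_A[e]=T_e\subseteq R_e$. So every tuple in such a join is a solution.
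\end{proof}

The next lemma turns a failure into a lower bound on $\lew(S)$. Marx~\cite{Marx} perturbs the logarithms of the table sizes to make them submodular. Our perturbation also makes them locally entropic, and it preserves all dependencies. Let $b_0$ be the least positive $b$ occurring in $\Delta$, or $1$ if there is none.

\begin{lemma}\label{lem:fail}
Let $\theta\in(0,1]$ and $\eta=\theta\,b_0\,2^{-n-2^n}$. If the procedure fails, then $\lew(S)\ge c/(1+\theta)$.
\end{lemma}

\begin{proof}
Take a state in which it fails. Put $\sigma(A)=\min\{c,\log_N|T_A|\}$ for $A\in\FFF$, and $\sigma(A)=c$ otherwise. Then $\sigma$ is monotone and $\sigma(\emptyset)=0$. Also $\sigma(e)\le1$ for $e\in E$, and $\sigma(Y)-\sigma(X)\le b$ for $(X,Y,b)\in\Delta$. We claim that
\begin{equation}\label{eq:sub}
\sigma(A\cup B)+\sigma(A\cap B)\le\sigma(A)+\sigma(B)+\eta .
\end{equation}
If $\sigma(A)=c$ or $\sigma(B)=c$, this follows from monotonicity. Otherwise $A,B\in\FFF$. If $A\cup B\in\FFF$, it follows from $|T_{A\cup B}|\le|T_A|\deg(B\mid A\cap B)$, because no split applies. If $A\cup B\notin\FFF$, it holds because no join applies.

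Call $Z\subseteq V$ \emph{closed} if $X\subseteq Z$ implies $Y\subseteq Z$ for every $(X,Y,0)\in\Delta$. Let $\cl(A)$ be the least closed superset of $A$. We have $\sigma(\cl(A))=\sigma(A)$. To see this, let $\sigma(A)<c$, and let $(X,Y,0)\in\Delta$ with $X\subseteq A$. Then $|T_Y|=|T_{A\cap Y}|$. Since no join applies, $A\cup Y\in\FFF$, and the dependency gives $|T_{A\cup Y}|=|T_A|$.

Now put
\[
\lambda=2^{2^n}\eta,\qquad u=\sum_{Z\text{ closed}}\chi_Z,\qquad h=\frac{\sigma+\lambda u}{1+\theta}.
\]
The function $h$ is monotone, vanishes on $\emptyset$, and satisfies $h(\cl(A))=h(A)$.

\emph{The function $h$ is a fitting polymatroid.} By the properties just noted, it suffices to check submodularity for incomparable closed sets $A$ and $B$. The set $A\cap B$ is closed, and $\chi_{A\cap B}$ satisfies the submodular inequality for $A,B$ with slack~$1$. Since $\lambda\ge\eta$, this absorbs the error in~\eqref{eq:sub}. Bounds with $b=0$ hold because $h$ depends only on closures. For $b>0$, we use $\lambda u\le2^n\lambda=\theta b_0$ to get $h(Y\mid X)\le(b+\theta b_0)/(1+\theta)\le b$. In the same way, $h(e)\le1$.

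\emph{Its width is at least $c/(1+\theta)$.} Every tree decomposition has a bag outside $\FFF$, and $\sigma$ equals $c$ on that bag.

\emph{It is $c/(1+\theta)$-entropic.} Let $h(U)<c/(1+\theta)$. We may assume that $U$ is closed. Then $\sigma(U)<c$, so $U\in\FFF$. For $A\subseteq U$, let $g(A)$ be the base-$N$ entropy of the restriction to $A$ of a uniformly random tuple of $T_U$. The function $g$ is almost entropic and depends only on closures. Each value of the restriction has probability at most $\deg(U\mid A)/|T_U|\le N^\eta/|T_A|$. Hence $D=\sigma-g$ takes values in $[0,\eta]$ on subsets of $U$.

Define numbers $\gamma_Z$ for the closed sets $Z\subsetneq U$, in order of decreasing size, by
\[
\sum_{Z'\text{ closed},\ Z\subseteq Z'\subsetneq U}\gamma_{Z'}=D(U)-D(Z).
\]
The $j$-th number has absolute value at most $2^{j-1}\eta$, so $|\gamma_Z|\le\lambda$ for all $Z$. Since $D(\cl(\emptyset))=0$, the numbers sum to $D(U)$. It follows that $D=\sum_Z\gamma_Z\chi_Z$ on the closed subsets of $U$, and therefore on all subsets of $U$. Thus, on $U$, the function $\sigma+\lambda u$ is $g$ plus a nonnegative combination of the functions $\chi_Z$. So it is almost entropic.
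\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:alg}]
Let $w=\max\{1,\lew(S)\}\le n$. Take $\theta=\epsilon/(4n)$, and $\eta$ as in Lemma~\ref{lem:fail}. Run the procedure for $c=1,\ 1+\epsilon/4,\ 1+2\epsilon/4,\dots$ until it does not fail. This does not require knowing $w$. By Lemma~\ref{lem:fail}, we stop with $c\le(1+\theta)w+\epsilon/4\le w+\epsilon/2$. So all tables have size at most $N^{w+3\epsilon/4}$.

Each step takes time linear in the table sizes, up to a factor that depends on $S$ and $\epsilon$ and a polylogarithmic factor. For cleaning, we keep for each tuple a list and a count of its remaining extensions. Lemma~\ref{lem:time} bounds the number of steps by a computable function of $S$ and $\epsilon$.

Each output is an acyclic instance with consistent tables. Its join is nonempty, can be optimized over by dynamic programming, and can be listed without backtracking~\cite{Yannakakis}. Duplicates between outputs are removed by sorting.
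\end{proof}

We next relate $\lew$ to information inequalities directly. Let $\entw_s(S)$ be the supremum of the widths of those fitting polymatroids whose substitutions into $s$ sets are all almost entropic. These are the polymatroids that satisfy every instance of every information inequality in $s$ variables.

\begin{proposition}\label{prop:s}
For every scheme $S$ and every $s\ge1$, we have $\lew(S)\le s\cdot\entw_s(S)$.
\end{proposition}

\begin{proof}
Let $h$ be a fitting $c$-entropic polymatroid of width at least $c>0$. Then $h'=\min\{h,c/s\}$ fits $S$ and has width $c/s$. Given $A_1,\dots,A_s$, let $J=\{i: h(A_i)<c/s\}$. We have $h(\bigcup_{i\in J}A_i)<c$, so
\[
g(I)=h\Bigl(\bigcup_{i\in I\cap J}A_i\Bigr)+\frac cs\,|I\setminus J|
\]
is almost entropic. The substitution of $A_1,\dots,A_s$ into $h'$ equals $\min\{g,c/s\}$, which is almost entropic by Lemma~\ref{lem:trunc}.
\end{proof}

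\section{An Application to Ordinary Hypergraphs}\label{sec:plain}

Theorem~\ref{thm:alg} improves on submodular width even without degree bounds. The example uses the \emph{V\'amos matroid}. Its ground set $Q$ consists of four pairs $A=\{a_1,a_2\}$, $B=\{b_1,b_2\}$, $C=\{c_1,c_2\}$ and $D=\{d_1,d_2\}$; we write unions by juxtaposition. The five \emph{planes} $AB$, $AC$, $AD$, $BC$ and $BD$ have rank~$3$. Every other set $X$ has rank $\rk(X)=\min\{|X|,4\}$.

The Zhang--Yeung inequality~\cite{ZY98} states that every almost entropic $h$ satisfies
\begin{equation}\label{eq:zy}
\begin{split}
&3h(AB)+3h(AC)+3h(BC)+h(AD)+h(BD)\\
&\qquad\ge\ 2h(A)+2h(B)+h(C)+h(CD)+4h(ABC)+h(ABD).
\end{split}
\end{equation}
The coefficients on each side sum to $11$. For the V\'amos matroid the left side is $33$ and the right side is $34$, so this matroid is not almost entropic.

\begin{theorem}\label{thm:plain}
There is a scheme $S$ with $17$ variables, hyperedges of size at most four, and no degree bounds, such that $\subw(S)=13/3$ and $\lew(S)\le13/3-1/33$. In particular, its instances can be solved in time $O(N^{4.31})$.
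\end{theorem}

\begin{proof}
Consider the bases $I_1=CD$, $I_2=\{a_1,a_2,b_1,c_1\}$ and $I_3=\{a_1,b_1,b_2,d_1\}$. Add three disjoint triples $W_1,W_2,W_3$ of new vertices with union $W$, and let $V=Q\cup W$. Form the graph in which $Q$ and $W$ are cliques and the neighbors in $Q$ of each vertex of $W_i$ are exactly $I_i$. The hyperedges of $S$ are the triangles of this graph and the five planes.

The polymatroid $X\mapsto(\rk(X\cap Q)+|X\cap W|)/3$ fits $S$. In any tree decomposition, walk from a bag containing $W$ to a bag containing $Q$, and stop at the last bag that contains $W$. If the walk ends there, this bag is $V$. Otherwise some $w\in W_i$ is missing from the next bag. Each vertex of $I_i$ shares a bag with $w$ and also lies in the last bag of the walk, so it lies in the bag where we stopped. Thus some bag contains $W\cup I_i$, and $\subw(S)\ge13/3$.

Now let $h$ be any fitting polymatroid. A clique $K$ with $|K|\ge3$ has $h(K)\le|K|/3$. Indeed, the increments of $h$ along an ordering of $K$ sum to $h(K)$, and any three of them sum to at most~$1$. For each $i$, the two bags $W\cup I_i$ and $V\setminus W_i$ form a tree decomposition. The first has value at most $3+4/3$. The second is covered by two triples and the planes $AC$ and $BD$, so it has value at most~$4$. Hence $\subw(S)=13/3$.

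Suppose that $h$ is $c$-entropic and has width at least $c=13/3-\gamma>4$. Then $h(W\cup I_i)\ge c$ for every $i$. For $X\subseteq I_i$, the set $W_i\cup(I_i\setminus X)$ is a clique, so
\[
h(X)\ \ge\ c-h(W\setminus W_i)-h\bigl(W_i\cup(I_i\setminus X)\bigr)\ \ge\ c-2-\frac{7-|X|}3\ =\ \frac{|X|}3-\gamma .
\]
Each set $Y$ on the right side of~\eqref{eq:zy} contains $\rk(Y)$ elements of some $I_i$. So the right side is at least $34/3-11\gamma$, while the left side is at most $11$. Since $h(Q)\le2<c$, inequality~\eqref{eq:zy} applies and gives $\gamma\ge1/33$.
\end{proof}

\section{Tractability Beyond Submodular Width}\label{sec:fd}

With functional dependencies, any gap of this kind can be amplified until one width is bounded and the other is not. We attach a copy of a matroid to every small set of variables, and repeat this on the enlarged set of variables. A polymatroid can accommodate all the copies without loss. If the matroid is not almost entropic, an entropy function loses a constant factor in every round.

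Let $M$ be a matroid of rank $r$ on $m$ elements, and let $k\ge1$. We define sets $P_0\subseteq\dots\subseteq P_k=P$ of \emph{points}, starting with $k$ points in $P_0$. For $0\le t<k$ and each nonempty $F\subseteq P_t$ with $|F|\le r$, create a new copy $Q_{t,F}$ of the ground set of $M$. The set $P_{t+1}$ consists of $P_t$ and all these copies. Each copy comes with the following \emph{rules}:
\begin{enumerate}
\item[(R1)] $F\to Q_{t,F}$ and $Q_{t,F}\to F$;
\item[(R2)] $X\to y$ for all $X\subseteq Q_{t,F}$ and $y\in Q_{t,F}$ with $\rk(X\cup\{y\})=\rk(X)$.
\end{enumerate}

To make the constraints ternary, we use variables that stand for sets of points. The scheme $S_{M,k}$ has a variable $z_X$ for every nonempty $X\subseteq P$ with $|X|\le m$. We identify a point $p$ with $z_{\{p\}}$. Every nonempty set of at most three variables is a hyperedge. There is a dependency $\{z_X,z_Y\}\to z_Z$ whenever $Z$ lies in the closure of $X\cup Y$ under the rules; here $X=Y$ is allowed. Let $\SSS_M=\{S_{M,k}:k\ge1\}$. This is a decidable class of functional schemes with complete primal graphs.

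If $h$ fits $S_{M,k}$, then induction on $|X|$ gives $h(z_X\mid X)=0$. The left side of each rule has between $1$ and $m$ points, so $h$ obeys all rules. Moreover, $h(p)\le1$ for every point $p$, and $h(V)=h(P_0)$.

\begin{lemma}\label{lem:high}
For every matroid $M$ we have $\subw(S_{M,k})\ge k/(3m)$. If $M$ is almost entropic, then also $\entw(S_{M,k})\ge k/(3m)$.
\end{lemma}

\begin{proof}
Start with $h(A)=|A|$ on $P_0$, and add the copies one at a time. We maintain that $h$ is at most $1$ on each point. To add $Q=Q_{t,F}$, define for a set $A$ of old points and $X\subseteq Q$
\begin{equation}\label{eq:ext}
h'(A\cup X)=\min\{h(A)+\rk(X),\ h(A\cup F)\}.
\end{equation}
This is the principal truncation of the direct sum $h(A)+\rk(X)$ at the set $F\cup Q$ by the amount $r$. By Lemma~\ref{lem:trunc} it is a polymatroid, and it is almost entropic if $h$ and $M$ are.

The function $h'$ agrees with $h$ on old points. On $Q$ it equals $\min\{\rk,h(F)\}$, so it obeys (R2) and is at most $1$ on each new point. Since $h(F)\le r$, we have $h'(Q)=h'(F\cup Q)=h(F)$, which gives (R1).

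In the end we have a polymatroid $h$ on $P$ that obeys all rules and has $h(P)=k$. Assign to a set $\{z_{X_1},\dots,z_{X_j}\}$ the value $h(X_1\cup\dots\cup X_j)/(3m)$. This polymatroid fits $S_{M,k}$ and has width $k/(3m)$.
\end{proof}

For the upper bound, consider all almost entropic polymatroids $g$ on the ground set $Q$ of $M$ that obey (R2) and are at most $1$ on each element. They form a compact set. Let $\rho=\rho(M)$ be the maximum of $g(Q)/r$ over this set. By scaling, every almost entropic $g$ that obeys (R2) satisfies
\begin{equation}\label{eq:rho}
g(Q)\le\rho\,r\cdot\max_{p\in Q}g(p).
\end{equation}

\begin{lemma}\label{lem:rho}
If $M$ is not almost entropic, then $\rho(M)<1$. For the V\'amos matroid, $\rho\le43/44$.
\end{lemma}

\begin{proof}
Let $g$ attain the maximum, and write $g(Q)=r-\gamma$. Given $X\subseteq Q$, take a maximal independent set $I\subseteq X$ and a basis $J\supseteq I$. By (R2), $g(X)=g(I)\le|I|$ and $g(I)\ge g(J)-|J\setminus I|=|I|-\gamma$. Thus $\rk(X)-\gamma\le g(X)\le\rk(X)$. If $\gamma=0$, then $g=\rk$, and $M$ is almost entropic. For the V\'amos matroid, \eqref{eq:zy} gives $33\ge34-11\gamma$, so $g(Q)\le4-1/11$.
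\end{proof}

\begin{lemma}\label{lem:low}
If $\rho=\rho(M)<1$, then $\lew(S_{M,k})\le(r+1)/(1-\rho)$ for every $k$.
\end{lemma}

\begin{proof}
Let $c>(r+1)/(1-\rho)$, and let $h$ be a fitting $c$-entropic polymatroid. We show that $h(V)<c$. For $t=k,k-1,\dots,0$ we construct a set $B_t\subseteq P$ such that
\begin{equation}\label{eq:inv}
h(B_t)\le r\sum_{j=0}^{k-t-1}\rho^j
\qquad\text{and}\qquad
h(p\mid B_t)\le\rho^{k-t}\quad\text{for all }p\in P_t .
\end{equation}
We start with $B_k=\emptyset$.

Suppose that $B=B_{t+1}$ has been constructed. Choose $p_1,\dots,p_r\in P_t$ greedily, with repetitions allowed, so that $p_j$ maximizes $h(p_j\mid B\cup\{p_1,\dots,p_{j-1}\})$. Put $F=\{p_1,\dots,p_r\}$ and $B_t=B\cup F$. Since $F\subseteq P_{t+1}$, we have $h(F\mid B)\le r\rho^{k-t-1}$. This gives the first part of~\eqref{eq:inv}.

Let $Q=Q_{t,F}$. By (R1), $h(B\cup Q)=h(B_t)\le r/(1-\rho)<c$. So $h$ is almost entropic on $B\cup Q$, and hence $g=h(\,\cdot\mid B)$ is almost entropic on $Q$. It obeys (R2). Since $Q\subseteq P_{t+1}$, it is at most $\rho^{k-t-1}$ on each element. For every $p\in P_t$, the greedy choice, (R1) and~\eqref{eq:rho} now give
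\[
r\cdot h(p\mid B_t)\ \le\ \sum_{j=1}^r h(p_j\mid B\cup\{p_1,\dots,p_{j-1}\})\ =\ h(F\mid B)\ =\ g(Q)\ \le\ r\rho^{k-t}.
\]
This is the second part of~\eqref{eq:inv}.

Finally, $k\rho^k\le\sum_{j\ge0}\rho^j$, and so
\[
h(V)=h(P_0)\le h(B_0)+k\rho^k\le\frac{r+1}{1-\rho}<c. \qedhere
\]
\end{proof}

\begin{theorem}\label{thm:fpt}
There is a decidable class $\SSS$ of functional schemes, with hyperedges of size at most three, such that $\SSS$ has unbounded submodular width and $\CSP(\SSS)$ is fixed-parameter tractable. Every instance conforming to some $S\in\SSS$ has at most $N^{220}$ solutions, and they can be listed in time $f(S)\cdot N^{221}$ for a computable $f$.
\end{theorem}

\begin{proof}
Take $\SSS=\SSS_M$ for the V\'amos matroid $M$. Its submodular width is unbounded by Lemma~\ref{lem:high}. Lemmas~\ref{lem:rho} and~\ref{lem:low} give $\entw(S)\le\lew(S)\le5\cdot44=220$ for all $S\in\SSS$. If an instance has solutions, the base-$N$ entropy of a uniformly random solution is a fitting almost entropic polymatroid. The primal graph is complete, so there are at most $N^{220}$ solutions. Now apply Theorem~\ref{thm:alg}.
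\end{proof}

\section{Hardness and a Dichotomy}\label{sec:hard}

We now show that large entropy can be used to encode cliques. An \emph{$\ell$-encoder} for a functional scheme consists of a table $\CCC$ on $V$, an integer $t\ge1$, hyperedges $e_1,\dots,e_\ell$, and a list of $2t$ \emph{bits} for each $e_j$. A bit of $e_j$ is a $\{0,1\}$-valued function of a single variable in $e_j$. We require that
\begin{enumerate}
\item[(E1)] $\CCC$ satisfies all dependencies;
\item[(E2)] $|\CCC[e]|\le2^{9t}$ for every hyperedge $e$;
\item[(E3)] the $2t\ell$ bits take every combination of values on $\CCC$.
\end{enumerate}

\begin{lemma}\label{lem:enc}
Every functional scheme $S$ with $\entw(S)>2\ell$ has an $\ell$-encoder.
\end{lemma}

\begin{proof}
Take a fitting almost entropic $h$ with $h(V)>2\ell$. Choose hyperedges $f_1,f_2,\dots$ greedily, each maximizing $\delta_i=h(f_i\mid f_1\cup\dots\cup f_{i-1})$. Then $1\ge\delta_1\ge\delta_2\ge\cdots$ and $\sum_i\delta_i=h(V)$. Some $i\ge0$ has $\delta_{i+\ell}>\delta_{i+1}/2$, since otherwise the sum would be at most $2\ell$. Put $e_j=f_{i+j}$ for $j\in[\ell]$, and $g=h(\,\cdot\mid f_1\cup\dots\cup f_i)/\delta_{i+1}$. Then $g$ is almost entropic and fits $S$.

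Let $K_j=e_j\setminus(e_1\cup\dots\cup e_{j-1})$. List the variables of $K_1,\dots,K_\ell$, in this order, as $v_1,\dots,v_s$, and put $\mu_a=g(v_a\mid v_1,\dots,v_{a-1})$. On each $K_j$ these numbers sum to at least $1/2$.

Let $\epsilon\in(0,1/8]$ be so small that $\kappa=(2|\Delta|+3)\epsilon$ satisfies $\kappa s\le1/16$. Choose a distribution whose entropy function is within $\epsilon/2$ of $g$. Take $8t$ independent copies of it, where $t$ is large, and put $L=2^{8t}$. Let $\CCC_0$ consist of the assignments $x$ with
\[
L^{-g(A)-\epsilon}\le\Pr[x_A]\le L^{-g(A)+\epsilon}\qquad\text{for all }A\subseteq V.
\]
By the law of large numbers, $\Pr[\CCC_0]\ge1/2$. Also $|\CCC_0[e]|\le L^{1+\epsilon}\le2^{9t}$, so every subset of $\CCC_0$ satisfies (E2).

For a bound $(X,Y,0)$ we have $g(X)=g(Y)$, so each $X$-value has at most $L^{2\epsilon}$ extensions in $\CCC_0[Y]$. Process the bounds in turn. For each $X$-value, keep only the extension that carries the most remaining probability. The resulting table satisfies (E1) and has probability at least $L^{-2\epsilon|\Delta|}/2$.

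Call a value of $(v_1,\dots,v_{a-1})$ a \emph{prefix}. While some prefix occurs in the table with fewer than $L^{\mu_a-\kappa}$ values of $v_a$, delete all assignments with this prefix. Given the prefix, each of those values has probability at most $L^{-\mu_a+2\epsilon}$. So the total probability deleted is at most $sL^{2\epsilon-\kappa}$, which is less than $L^{-2\epsilon|\Delta|}/2$ for large $t$. A nonempty table $\CCC$ remains.

Put $\beta_a=\max\{0,\lfloor8t(\mu_a-2\kappa)\rfloor\}$. Map the values of $v_a$ independently and uniformly to $\{0,1\}^{\beta_a}$. If $\beta_a>0$, each prefix in $\CCC$ has at least $L^\kappa2^{\beta_a}$ continuations. They all miss a given string with probability at most $\exp(-L^\kappa)$. The number of prefixes and strings is polynomial in $L$. So for large $t$ there are maps under which every prefix can be continued with every string. By induction on $a$, all the resulting bits together take every combination of values. Each $K_j$ receives at least $8t(1/2-2\kappa s)-s\ge3t-s\ge2t$ bits, and we keep $2t$ of them.
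\end{proof}

\begin{theorem}\label{thm:hard}
Let $\SSS$ be a recursively enumerable class of functional schemes with complete primal graphs. If $\SSS$ has unbounded entropic width, then $\CSP(\SSS)$ is \Wone-hard.
\end{theorem}

\begin{proof}
Let $(G,k)$ be an instance of \textsc{Clique} with $2\le k\le|V(G)|$, and put $\ell=\binom k2$. Search for a scheme in $\SSS$ together with an $\ell$-encoder. Encoders are finite objects that can be checked, so by Lemma~\ref{lem:enc} the search ends in time depending only on $k$.

Let $q=\lceil(\log_2|V(G)|)/t\rceil$, and name the vertices of $G$ by distinct strings of $tq$ bits. Each variable takes $q$-tuples of values, and we start with the tables $R_e=\CCC[e]^q$. By (E1) they satisfy the dependencies. By (E2) they have size at most $2^{9t}|V(G)|^9$.

Each $e_j$ now carries $2tq$ bits, which we read as two names. Match $e_1,\dots,e_\ell$ with the pairs of positions in $[k]$, and assign the two names of $e_j$ to the two positions of its pair. Delete the tuples of $R_{e_j}$ whose names are not those of adjacent vertices. Next, consider two names assigned to the same position, and their bits at the same index. Each of the two bits depends on one variable, and some hyperedge contains both variables. Delete from its table the tuples in which these bits differ. Do this for all such pairs of bits. Deletions preserve dependencies.

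A solution gives each position a single vertex, and these vertices are pairwise adjacent. Conversely, a clique prescribes values for all bits. By (E3), some $q$ tuples of $\CCC$ produce these values, and together they form a solution.
\end{proof}

\begin{theorem}\label{thm:dich}
For every matroid $M$, the class $\SSS_M$ has unbounded submodular width. If $M$ is almost entropic, then $\CSP(\SSS_M)$ is \Wone-hard. Otherwise it is fixed-parameter tractable.
\end{theorem}

\begin{proof}
The first two claims follow from Lemma~\ref{lem:high} and Theorem~\ref{thm:hard}. The third follows from Lemmas~\ref{lem:rho} and~\ref{lem:low} and Theorem~\ref{thm:alg}.
\end{proof}

One might hope to repair submodular width by adding some information inequalities, or by using only polymatroids with a linear representation. To address this, call $\KKK$ a \emph{cone family} if it assigns to each finite set a closed convex cone of polymatroids, contains a nonzero polymatroid, and is closed under substitution and principal truncation. The \emph{$\KKK$-width} of a scheme is the supremum of the widths of the fitting members of $\KKK$. Submodular width and entropic width are both of this form.

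\begin{theorem}\label{thm:unique}
Assume $\FPT\neq\Wone$. Let $\KKK$ be a cone family such that, for every decidable class $\SSS$ of functional schemes, $\CSP(\SSS)$ is fixed-parameter tractable exactly when $\SSS$ has bounded $\KKK$-width. Then $\KKK$ is the family of almost entropic polymatroids.
\end{theorem}

\begin{proof}
Substitution into a nonzero member shows that $\KKK$ contains every $\chi_Z$. It is also closed under direct sums and conditioning. So the proof of Lemma~\ref{lem:high} shows that $\SSS_M$ has unbounded $\KKK$-width if $M\in\KKK$. If $M\notin\KKK$, define $\rho$ with $\KKK$ in place of the almost entropic polymatroids. The proofs of Lemmas~\ref{lem:rho} and~\ref{lem:low} then give $\rho<1$ and $h(V)\le(r+1)/(1-\rho)$ for all fitting $h\in\KKK$. By Theorem~\ref{thm:dich}, the matroids in $\KKK$ are therefore exactly the almost entropic ones.

We pass from matroids to polymatroids by free expansion; see~\cite{Matus}. Let $g$ be a nonzero integer polymatroid. For each element $v$, add $g(v)$ new points, one at a time. For each of them use~\eqref{eq:ext} with $F=\{v\}$ and the one-element matroid. The new points form a matroid $M_g$. The points added for $v$ determine $v$ and are determined by it, so $g$ is a substitution of $M_g$. Hence any cone family contains $g$ if and only if it contains $M_g$.

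Thus $\KKK$ and the almost entropic family have the same rational points. On each ground set, both are closed convex cones. Both have full dimension among the functions that vanish on $\emptyset$, because the $\chi_Z$ span that space. So they are equal.
\end{proof}

Yashfe~\cite{Yashfe} showed that it is undecidable whether a given integer polymatroid is almost entropic. The matroid $M_g$ can be computed from $g$. Hence, unless $\FPT=\Wone$, no algorithm decides from $M$ whether $\CSP(\SSS_M)$ is fixed-parameter tractable.

Finally, two variables on the left side of a dependency are needed for Theorem~\ref{thm:fpt}. With one variable, the familiar device of closing hyperedges under dependencies~\cite{GLVV,CK} leads back to Marx's theorem.

\begin{proposition}\label{prop:unary}
Let $\SSS$ be a recursively enumerable class of functional schemes in which each dependency has exactly one variable on its left side. If $\SSS$ has unbounded submodular width, then $\CSP(\SSS)$ is \Wone-hard.
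\end{proposition}

\begin{proof}
For $S\in\SSS$, let $S^*$ be the scheme with hyperedges $\cl(e)$, $e\in E$, and no degree bounds. Every polymatroid fitting $S$ fits $S^*$, and every tree decomposition of $S^*$ is one of $S$. So $\subw(S^*)\ge\subw(S)$. CSP is \Wone-hard on every recursively enumerable class of hypergraphs of unbounded submodular width~\cite{Lanzinger}, and hence on the schemes $S^*$.

Given an instance of $S^*$, let each variable $v$ of $S$ take assignments of $\cl(v)$ as its values. Let the table of $e$ consist of the tuples $(\tau|_{\cl(v)})_{v\in e}$ with $\tau\in R_{\cl(e)}$. This instance conforms to $S$, and every solution of the given instance yields a solution of it. Conversely, take a solution of the new instance. If $u\in\cl(v)$, a chain of dependencies leads from $v$ to $u$, so the values of $v$ and $u$ agree at $u$. Since $\cl(e)=\bigcup_{v\in e}\cl(v)$, the values combine into a solution of the given instance.
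\end{proof}

\section{Concluding Remarks}\label{sec:concl}

Submodular width is not the optimal exponent for join-based algorithms, even on ordinary hypergraphs. Under functional dependencies it does not characterize fixed-parameter tractability either. No width defined by a cone family does, with the possible exception of entropic width. These results concern the boundary of tractability and are not practical: the function $f$ in Theorem~\ref{thm:alg} is very large, and $S_{M,k}$ can have size doubly exponential in $k$.

Two questions separate our results from a full classification of functional schemes. The first is whether Theorem~\ref{thm:hard} holds for all primal graphs. Our reduction compares bits through a shared hyperedge, and dependencies may prevent sending them along longer paths. The second is whether bounded entropic width always implies fixed-parameter tractability. By Proposition~\ref{prop:s} it does whenever the bound follows from information inequalities in a bounded number of variables, so a counterexample would need inequalities in arbitrarily many variables.

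\end{document}
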